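\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Gal}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

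\title{A Kupka-Smale theorem for the steadily forced Navier-Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Navier-Stokes equations on the two- or three-torus, with a generic time-independent force, have the Kupka-Smale property: all equilibria and periodic orbits are hyperbolic, and all connections between them are transverse. The exceptional forces form a meagre set of Gaussian measure zero. For a generic force we also show that, as the viscosity ranges over all positive values, equilibria and periodic orbits undergo only nondegenerate saddle-node, Hopf, period-doubling and Neimark-Sacker bifurcations. The difficulty is that a steady force cannot depend on the state of the fluid. We use high-order interactions of short shear waves to show that an analytic identity between finite dimensional data of an orbit, if valid for all nearby steady forces, remains valid when an arbitrary polynomial vector field in finitely many modes is added to the equations.
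\end{abstract}

\begin{center}
{\bf\small Keywords}\\
{\small Navier-Stokes equations $\cdot$ periodic orbits $\cdot$ Kupka-Smale property $\cdot$ generic bifurcations}

\medskip
{\bf\small Mathematics Subject Classification (2020)}\\
{\small 35Q30 $\cdot$ 35B10 $\cdot$ 35B32 $\cdot$ 37C20 $\cdot$ 37L10}
\end{center}

\section{Introduction}\label{s:intro}

An incompressible fluid on the torus $\T^d=(\R/2\pi\Z)^d$, $d\in\{2,3\}$, stirred by a steady force $f=f(x)$, obeys
\begin{equation}\label{eq:NS}
\left\{\begin{aligned}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=f,\\
\nabla\cdot u&=0,
\end{aligned}\right.
\end{equation}
with velocity $u$, pressure $p$ and viscosity $\nu>0$. We write $H^s$ for the Sobolev space of divergence free fields with zero average. The strong solutions of \eqref{eq:NS} form a local semiflow on $H^1$, global if $d=2$, and all orbits in this paper are orbits of that semiflow. At large viscosity a single equilibrium is the only limit state \cite{Serrin}. As $\nu$ decreases, one observes new equilibria, spontaneous oscillations and eventually turbulence. Ruelle and Takens \cite{RT} proposed to explain this by treating the equations of motion as a \emph{generic} family of vector fields. A large numerical literature now describes turbulence through equilibria, periodic orbits and their connections, see the review by Kawahara, Uhlmann and van Veen \cite{KUV}.

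In finite dimensions it is known what to expect. Kupka \cite{Kupka} and Smale \cite{Smale} proved that the equilibria and periodic orbits of a generic vector field are hyperbolic and that their invariant manifolds meet transversally. Sotomayor \cite{Sotomayor} described how this fails in generic one-parameter families. Kupka-Smale type results were obtained for delay equations by Mallet-Paret \cite{MP}, and for scalar parabolic equations by Brunovsk\'y and Pol\'a\v{c}ik \cite{BP} and by Brunovsk\'y, Joly and Raugel \cite{BJR}. These works all perturb the nonlinearity. In \eqref{eq:NS} the nonlinearity is prescribed, and only the force is at our disposal.

For equilibria, Foias and Temam \cite{FT77,FT78} showed that a generic force has finitely many, none with a zero eigenvalue, and that they form smooth curves as $\nu$ varies. Saut and Temam \cite{ST} treated generic boundary data. For periodic orbits of the autonomous equations, nondegeneracy has either been assumed, as in the bifurcation theorems of Iooss \cite{Iooss72} and Joseph and Sattinger \cite{JS}, or verified one example at a time. Van den Berg, Breden, Lessard and van Veen \cite{BBLV} gave computer-assisted proofs of two spontaneous periodic orbits under Taylor-Green forcing. Arioli and Koch \cite{AK} validated a Hopf bifurcation. Cadiot \cite{Cadiot} recently validated a hyperbolic periodic orbit with a transverse homoclinic connection in Kolmogorov flow. To our knowledge, it has remained open whether the periodic orbits of a generic steady force are even isolated.

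The usual transversality argument fails for a simple reason. A degenerate periodic orbit carries a periodic solution $\psi$ of the adjoint equation. To first order, a change $g$ of the force acts on the degeneracy through $\langle\int\psi\,dt,g\rangle$, and nothing prevents the time average of $\psi$ from vanishing. We overcome this obstacle by going to arbitrarily high order.

Let $\FF$ be a real separable Banach space of forces, continuously embedded in $H^2$, in which the trigonometric polynomials form a dense subspace. Examples are $H^s$ with $s\ge2$, and the spaces of geometrically decaying Fourier coefficients used in \cite{BBLV}. We call a subset of $\FF$ \emph{negligible} if it is covered by countably many zero sets of real analytic functions, each defined on an open ball and not identically zero. Negligible sets are meagre, and are null for every Gaussian measure of full support (Lemma~\ref{l:negligible}).

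\begin{theorem}\label{th:KS}
Let $d\in\{2,3\}$ and $\nu>0$. For every $f\in\FF$ outside a negligible set, all equilibria and all periodic orbits of \eqref{eq:NS} are hyperbolic, and their stable and unstable manifolds intersect transversally along every homoclinic and heteroclinic orbit.
\end{theorem}

In the second result the force is fixed and the viscosity varies.

\begin{theorem}\label{th:bif}
Let $d\in\{2,3\}$. For every $f\in\FF$ outside a negligible set, the conclusion of Theorem~\ref{th:KS} holds for all but countably many $\nu>0$. Moreover, for \emph{every} $\nu>0$ at most one equilibrium or periodic orbit is not hyperbolic. Its critical spectrum is simple and consists of
\begin{itemize}
\item the eigenvalue $0$ (saddle-node) or one imaginary pair (Hopf), for an equilibrium;
\item the eigenvalue $1$ (saddle-node), the eigenvalue $-1$ (period doubling), or one conjugate pair of eigenvalues which are not roots of unity (Neimark-Sacker), for the Poincar\'e map of a periodic orbit.
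\end{itemize}
In each case the leading nonlinear coefficient of the normal form, $a$ in \eqref{eq:normalforms}, is nonzero, and $\nu$ unfolds the bifurcation transversally.
\end{theorem}

\begin{corollary}\label{c:finite}
Let $d=2$, $\nu>0$, and let $f$ be as in Theorem~\ref{th:KS}. For every $T>0$, equation \eqref{eq:NS} has only finitely many periodic orbits of period at most $T$.
\end{corollary}

So, as far as equilibria, periodic orbits and their local bifurcations are concerned, the genericity postulated by Ruelle and Takens holds within the Navier-Stokes equations themselves. For almost every force, the nondegeneracy on which Newton-Kantorovich validations such as \cite{BBLV,Cadiot} rely holds for all orbits at once. Any homoclinic orbit to a periodic orbit is then transverse, which is the hypothesis of the horseshoe theorem of Hale and Lin \cite{HaleLin}.

Some exceptions are unavoidable, since an equilibrium which breaks a continuous symmetry of the force is never hyperbolic. Our theorems do not decide whether a given force is exceptional, and they do not produce orbits. They do not cover domains with walls, or possibly singular weak solutions in three dimensions.

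The proof, which uses no computer, runs as follows. We write each type of orbit as a zero of a map $\F$ in Fourier space and reduce to finitely many analytic equations. If a degeneracy occurs for a non-negligible set of forces, the reduced equations satisfy an analytic identity on an open set of forces. We differentiate this identity $q+1$ times along forces which drive shear waves of frequency $N$, and let $N\to\infty$. The limit is the derivative of the identity along a linear differential operator of order $q$. As the orbit is analytic in space, these operators together determine the derivative along every linear map between finitely many Fourier modes. A second limit produces products of such maps. The identity therefore survives all polynomial perturbations of the equations, and these are easily seen to destroy the degeneracy.

Several ingredients have precedents. That small-scale flows induce new terms in the large-scale equations is familiar from the anisotropic kinetic alpha effect \cite{FSS} and from eddy viscosity \cite{DF}. Enlarging a space of perturbations through the nonlinearity is the idea of the Agrachev-Sarychev method in control theory \cite{AS}, where the force depends on time. High-order linearization along interacting waves is used in inverse problems \cite{KLU}, and our zero finding problems are invariance equations in the sense of \cite{CFL}. Vakulenko \cite{Vakulenko} realized prescribed hyperbolic dynamics in a convection model by specially chosen data, whereas we need information near every orbit of every force.

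Section~\ref{s:setup} sets up the zero finding problem and states a general transversality theorem. Section~\ref{s:estimates} contains the two high-frequency limits, from which that theorem is deduced in Section~\ref{s:identities}. The results above are proved in Section~\ref{s:application}, using a regularity lemma from the Appendix.

\section{The transversality approach}\label{s:setup}

We first formulate one zero finding problem which covers all the orbits of interest, and state Theorem~\ref{th:trans}. We then collect two facts on negligible sets and carry out the reduction to finite dimensions.

\subsection{The zero finding problem in Fourier space}

Let $\PP$ be the projection onto divergence free fields of zero average, and put
\[
B(u,w)=\PP\,(u\cdot\nabla)w,\qquad B_s(u,w)=B(u,w)+B(w,u).
\]
The substitution $u(t)=\nu\tilde u(\nu t)$ replaces $(\nu,f)$ by $(1,\mu f)$, where $\mu=\nu^{-2}$. From now on the viscosity is $1$, and varying $\nu$ means varying the amplitude $\mu$ of the force.

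The dependence of an orbit on time, and on any auxiliary variables, is described by an algebra of coefficients.

\begin{definition}\label{d:model}
A \emph{model} consists of a separable commutative real Banach algebra $\A$ with unit, a Banach space $\A^1\ni1$ densely and continuously embedded in $\A$, and bounded operators $D_\lambda:\A^1\to\A$ depending affinely on $\lambda$ in an open subset of $\R^p$. We require for each $\lambda$ that $D_\lambda1=0$, and that $D_\lambda+R$ is invertible for all large $R$, with
\begin{equation}\label{eq:resolvent}
R\,\|(D_\lambda+R)^{-1}a\|_{\A}+\|(D_\lambda+R)^{-1}a\|_{\A^1}\le C\|a\|_\A .
\end{equation}
\end{definition}

The basic example is $\A=C(\R/2\pi\Z)$ with $D_\lambda=\lambda\partial_t$, $\lambda>0$, which describes periodic orbits of unknown frequency. By a Neumann series, \eqref{eq:resolvent} holds uniformly for complex $\lambda$ near a given real one. By density of $\A^1$,
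\begin{equation}\label{eq:strong}
R(D_\lambda+R)^{-1}a\to a\quad\text{as }R\to\infty,\qquad\text{for all }a\in\A.
\end{equation}

For a series $u=\sum_{k\in\Z^d}u_ke^{ik\cdot x}$ with coefficients in $(\A\otimes\C)^d$, and $\sigma\ge0$, let
\[
\|u\|_\sigma=\sum_k(1+|k|)^\sigma\|u_k\|_\A .
\]
The corresponding space is $\ell^1_\sigma$, and $\Pi_K$ is the projection onto the modes $|k|\le K$. For divergence free $u$ we have
\begin{equation}\label{eq:B}
\|B(u,w)_k\|_\A\le C|k|\sum_l\|u_l\|_\A\|w_{k-l}\|_\A .
\end{equation}
Let $\Y$ consist of the real, divergence free elements of $\ell^1_0$ with zero average, and let $\X\subset\Y$ be defined by the norm $\sum_k(|k|^2\|u_k\|_\A+\|u_k\|_{\A^1})$. Since $d\le3$, the space $\FF$ embeds in $\Y$. For $W=(\lambda,u)\in\R^p\times\X$ we set
\[
\F(W,f)=D_\lambda u-\Delta u+B(u,u)-f\in\Y .
\]

A \emph{Galerkin field} is a polynomial map $G:H^1\to H^1$ such that $G(u)=\Pi_KG(\Pi_Ku)$ for some $K$. These fields form a vector space $\Gal$, with complexification $\Gal_\C$, whose constant elements are the trigonometric polynomial forces. Being polynomial, they also act on $\X$.

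\begin{definition}
A zero $W=(\lambda,u)$ of $\F(\cdot,f)$ is \emph{unfoldable} if $D_W\F$ is Fredholm there and
$\Ran D_W\F+\{G(u):G\in\Gal\}=\Y$.
\end{definition}

\begin{theorem}\label{th:trans}
For every model there is a negligible set outside of which each $f\in\FF$ has the following properties.
\begin{itemize}
\item[\textup{(a)}] $\Ran D_W\F=\Y$ at every unfoldable zero of $\F(\cdot,f)$.
\item[\textup{(b)}] $\Ran D_W\F+\R f=\Y$ at every unfoldable zero of $\F(\cdot,\mu f)$, for every $\mu>0$.
\end{itemize}
\end{theorem}

\subsection{Negligible sets}

\begin{lemma}\label{l:negligible}
A negligible set is meagre, and is null for every Gaussian measure of full support on $\FF$.
\end{lemma}
\begin{proof}
Let $\Phi\not\equiv0$ be analytic on a ball. Its zero set is relatively closed with empty interior. Choose a countable set of Cameron-Martin directions which is dense in $\FF$. Each zero of $\Phi$ lies in one of the countably many sets $\{\Psi=0,\ \partial_g\Psi\ne0\}$, where $g$ is such a direction and $\Psi$ is an iterated derivative of $\Phi$ along such directions. This set meets each line parallel to $g$ in a countable set, and the conditional measures on these lines have no atoms.
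\end{proof}

The next lemma replaces Sard's theorem. It will be important that the map $y$ depends on $f$ only through $\E(f)$.

\begin{lemma}\label{l:branch}
Let $\E$ be an analytic map from an open subset of $\FF$ to a Banach space $\OO$, and let $\Theta$ be an analytic map from an open subset of $\R^n\times\OO$ to a Euclidean space. Suppose that the set of $f$ for which $\Theta(\cdot,\E(f))$ has a zero is not negligible. Then there are a trigonometric polynomial $f_*$ and an analytic map $y$, from a neighborhood of $\E(f_*)$ in $\OO$ to $\R^n$, such that
\[
\Theta\bigl(y(\E(f)),\E(f)\bigr)=0\qquad\text{for all $f$ near }f_* .
\]
\end{lemma}
\begin{proof}
It suffices to obtain the identity on some open set of forces, since that set contains a trigonometric polynomial. We use induction on $n$. By separability we may restrict $(y,f)$ to a product of balls $Y\times U$. If $\Theta(y,\E(f))$ vanishes on $Y\times U$, a constant map $y$ will do. For $n=0$ this is the only possibility.

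Otherwise, the forces for which $\Theta(\cdot,\E(f))$ vanishes on all of $Y$ form a negligible set, and we discard them. At each remaining zero, some $y$-derivative $\Theta'$, of order $\ge0$, of some component of $\Theta$ vanishes and has nonzero $y$-gradient. Near this point of $\R^n\times\OO$, the equation $\Theta'=0$ expresses one coordinate of $y$ as an analytic function of the other coordinates and of the element of $\OO$. Countably many such graphs cover the remaining zeros. Hence one of them carries zeros for a non-negligible set of forces. We apply the induction hypothesis to the restriction of $\Theta$ to this graph.
\end{proof}

\subsection{The finite dimensional reduction}\label{s:reduction}

Let $W_0$ be an unfoldable zero of $\F(\cdot,f_0)$, and let $n$ and $n'$ be the dimensions of the kernel and cokernel of $D_W\F$. Choose $h_1,\dots,h_{n'}\in\Y$, with finitely many modes, spanning a complement of the range. Choose a bounded linear map $\pi:\R^p\times\X\to\R^n$ which is injective on the kernel and depends only on $\lambda$ and finitely many modes of $u$. We consider
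\begin{equation}\label{eq:bordered}
\F(W,f)-G(u)-\sum_{i=1}^{n'}E_ih_i=0,\qquad \pi(W-W_0)=z,
\end{equation}
with unknowns $(W,E)$ and parameters $(z,f,G)$. Let $\LL$ be the derivative of the left-hand sides with respect to $(W,E)$. It is invertible at the base point.

After complexification, the implicit function theorem gives a holomorphic solution for $G=0$ and $(z,f)$ in a neighborhood $\UU$ of $(0,f_0)$. We take $\UU$ so small that the solution is bounded, $\LL$ is invertible and \eqref{eq:resolvent} holds uniformly. Over a compact subset of $\UU$, the solution extends holomorphically to small $G$ in any finite dimensional subspace of $\Gal_\C$. We denote it by $W(z,f,G)$, $E(z,f,G)$.

Define the linear map $\Lambda$, which depends on the parameters, by
\[
\Lambda h=\dot E,\qquad\text{where }\ \LL(\dot W,\dot E)=(h,0).
\]
The derivatives of $E$ along a force $g$ and along a Galerkin field $G'$ are
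\begin{equation}\label{eq:dE}
\partial_gE=\Lambda g,\qquad \partial_{G'}E=\Lambda\,G'(u).
\end{equation}
For $G=0$, the zeros of $\F$ near $(W_0,f_0)$ correspond to the real zeros of $E$. At such a zero, $h\in\Ran D_W\F$ if and only if $\Lambda h\in\Ran D_zE$. Since $\Lambda$ is onto, it identifies the two cokernels. As $W_0$ is unfoldable, we may shrink $\UU$ so that
\begin{equation}\label{eq:unfold}
\Ran D_zE+\{\partial_GE:G\in\Gal\}=\R^{n'}\qquad\text{at all real points of }\UU.
\end{equation}
We call these data a \emph{chart}. All zeros in a chart are unfoldable. By separability, countably many charts cover all unfoldable zeros of all forces.

\section{Estimates for high-frequency perturbations}\label{s:estimates}

We now compute certain high-order derivatives of $E$. After some uniform bounds and a calculus of wave packets, one subsection is devoted to each of the two limits.

Fix a chart. Throughout this section $(z,f,G)$ ranges over a compact set of complex parameters, with $f$ and $G$ in fixed finite dimensional spaces of trigonometric polynomials and of Galerkin fields. All bounds are uniform on this set. We choose $K$ so that $f$, $G$, $\pi$ and the $h_i$ involve only modes $|k|\le K$.

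\subsection{Uniform estimates}

The first assertion below is a version of the spatial analyticity theorem of Foias and Temam \cite{FT89}.

\begin{lemma}\label{l:uniform}
There is $\rho>0$ such that $\|u_k\|_{\A^1}\le Ce^{-\rho|k|}$. If $\LL(\dot W,\dot E)=(h,0)$ with $\dot W=(\dot\lambda,w)$, then for every integer $\sigma\ge0$
\[
|\dot\lambda|+|\dot E|+\|w\|_{\sigma+2}+\sum_k(1+|k|)^\sigma\|w_k\|_{\A^1}\le C_\sigma\|h\|_\sigma .
\]
\end{lemma}
\begin{proof}
For large $K'>K$, the tail $u'=(I-\Pi_{K'})u$ is a fixed point of
\[
u'\mapsto-(D_\lambda-\Delta)^{-1}(I-\Pi_{K'})B(\Pi_{K'}u+u',\Pi_{K'}u+u').
\]
Let $M$ bound $\|u\|_0$, and use the norms $\sum_ke^{\rho|k|}\|u_k\|_\A$ with $\rho=0$ and $\rho=1/K'$. In both, $\Pi_{K'}u$ has norm at most $3M$. In both, the bilinear operator has norm at most $C/K'$, by \eqref{eq:resolvent} and \eqref{eq:B}. For $K'$ large the map thus contracts the ball of radius $M$ in both norms, and the two fixed points coincide. This gives exponential decay in $\A$, and then in $\A^1$ by \eqref{eq:resolvent}, with a smaller $\rho$.

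The second bound holds for $\sigma=0$ because $\LL$ is invertible. For $|k|>K'$,
\[
(D_\lambda+|k|^2)w_k=h_k-B_s(u,w)_k-(\dot\lambda\cdot\partial_\lambda D_\lambda)u_k .
\]
Since $\|B_s(u,w)\|_\sigma\le C_\sigma\|w\|_{\sigma+1}$, the general case follows by induction.
\end{proof}

\subsection{Wave packets}

Fix orthonormal vectors $\xi,\theta\in\R^d$, write $\partial=\theta\cdot\nabla$, and choose $k_N\in\Z^d$ with $k_N/N\to\xi$. We write $O(N^{-\infty})$ for quantities which decay faster than every power of $N$; for fields this is meant in every $\ell^1_\sigma$.

\begin{definition}
A \emph{packet of type} $(m,a)\in\Z^2$ is a sequence of divergence free fields of zero average,
\[
w=N^ae^{imk_N\cdot x}V^N,
\]
such that in every $\ell^1_\sigma$ the sequence $V^N$ is uniformly bounded and converges for each value of the parameters. Its limit $V$ is the \emph{profile} of $w$.
\end{definition}

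Adding a term $O(N^{-\infty})$ changes neither type nor profile. If $m\ne0$, then $\Pi_{N/2}w=O(N^{-\infty})$.

\begin{lemma}\label{l:response}
Let $h$ be a packet of type $(m,a)$, $m\neq0$, with profile $V$, and let $\LL((\dot\lambda,w),\dot E)=(h,0)$. Then $w$ is a packet of type $(m,a-2)$ with profile $V/m^2$, and $\dot\lambda,\dot E=O(N^{-\infty})$.
\end{lemma}
\begin{proof}
Put $\Pi'=I-\Pi_{N/2}$ and consider
\[
w'+(D_\lambda-\Delta)^{-1}\Pi'B_s(u,w')=(D_\lambda-\Delta)^{-1}\Pi'h
\]
in the norm $\sum_k(1+|k-mk_N|)^\sigma\|w_k'\|_\A$. By \eqref{eq:resolvent}, \eqref{eq:B} and Lemma~\ref{l:uniform}, the operator in the second term has norm at most $C_\sigma/N$. By \eqref{eq:resolvent} and \eqref{eq:strong}, the right-hand side is a packet of type $(m,a-2)$ with profile $V/m^2$. A Neumann series shows that the same is true of $w'$. For $N>2K$, neither $G$ nor $\pi$ involves the modes of $w'$. Hence
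\[
\LL((0,w'),0)=\bigl(h+\Pi_{N/2}(B_s(u,w')-h),\,0\bigr)=\bigl(h+O(N^{-\infty}),\,0\bigr),
\]
and Lemma~\ref{l:uniform} controls the correction.
\end{proof}

The interaction of two packets loses no power of $N$, because they are nearly parallel shear flows.

\begin{lemma}\label{l:product}
Let $w,w'$ be packets of types $(m,a)$ and $(m',a')$, with $m,m'\ne0$. Then $B(w,w')$ is a packet of type $(m+m',a+a')$. If the profiles of $w,w'$ are $\beta\theta$ and $\beta'\theta$, with scalar $\beta,\beta'$, then $B_s(w,w')$ has profile
\begin{equation}\label{eq:product}
\Bigl[\Bigl(1-\frac m{m'}\Bigr)\beta\,\partial\beta'+\Bigl(1-\frac{m'}m\Bigr)\beta'\,\partial\beta\Bigr]\theta
\end{equation}
when $m+m'\ne0$. When $m+m'=0$, its profile is the image of \eqref{eq:product} under $\PP$.
\end{lemma}
\begin{proof}
Incompressibility gives $im\,k_N\cdot V^N=-\nabla\cdot V^N$. We therefore have the exact identity
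\[
(w\cdot\nabla)w'=N^{a+a'}e^{i(m+m')k_N\cdot x}\Bigl[(V^N\cdot\nabla)V'^N-\frac{m'}m(\nabla\cdot V^N)V'^N\Bigr].
\]
If $m+m'\ne0$, the projection $\PP$ acts on the bracket, in the limit, as the orthogonal projection onto $\xi^\perp$. That projection fixes $\theta$.
\end{proof}

\subsection{Linear terms from steady forces}

Fix $j\in\Z^d$ and an integer $q\ge2$. We use $q+1$ steady shear waves,
\[
v_0=\PP\bigl(\theta e^{i(j-qk_N)\cdot x}\bigr),\qquad v_1=\dots=v_q=\PP\bigl(\theta e^{ik_N\cdot x}\bigr).
\]
They are packets of types $(m_i,0)$, with $m_0=-q$ and $m_1=\dots=m_q=1$. For $s\in\C^{q+1}$ let
\[
v=\sum_is_iv_i,\qquad g_N(s)=-\Delta v+B(v,v).
\]
Thus $g_N(s)$ is the steady force which sustains $v$. For $I\subset\{0,\dots,q\}$, a superscript $I$ denotes the derivative $\prod_{i\in I}\partial_{s_i}$ at $s=0$. We call $I$ \emph{proper} if it is neither empty nor the whole set.

\begin{proposition}\label{p:linear}
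The derivatives of $E(z,f+g_N(s),G)$ satisfy $E^I=O(N^{-\infty})$ for proper $I$, and
\[
N^{2q-1}E^{\{0,\dots,q\}}\to C_q\,\Lambda(G_qu)
\]
boundedly and pointwise in the parameters. Here $C_q\ne0$ depends only on $q$, and
\begin{equation}\label{eq:Gq}
G_qu=\PP\Bigl(\theta\,\partial^{q-1}\bigl[q\,e^{ij\cdot x}\partial(\xi\cdot u)+\partial(e^{ij\cdot x}\,\xi\cdot u)\bigr]\Bigr).
\end{equation}
\end{proposition}
\begin{proof}
For large $N$ we have $\Pi_Kv=0$, and also $D_\lambda v=0$. Replacing the unknown $u$ by $v+u$ therefore removes $g_N(s)$ from \eqref{eq:bordered} and adds $B_s(v,u)$ to the left-hand side of the first equation. It does not change $\lambda$ or $E$. Differentiation gives $\LL(W^I,E^I)=(h^I,0)$ for nonempty $I$, where $u^\emptyset=u$ and
\begin{equation}\label{eq:recursion}
h^I=-\sum_{i\in I}B_s(v_i,u^{I\setminus\{i\}})-\sum_{\emptyset\ne J\subsetneq I}B(u^J,u^{I\setminus J})+\mathfrak r^I .
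\end{equation}
The remainder $\mathfrak r^I$ comes from $D_\lambda u$ and $G(u)$. Each of its terms has a factor $\lambda^J$ or $\Pi_Ku^J$ with $\emptyset\ne J\subsetneq I$.

For proper $I$, the integer $m_I=\sum_{i\in I}m_i$ is nonzero. We claim that $u^I$ is then a packet of type $(m_I,1-2|I|)$ with a profile $\beta^I\theta$, and that $\lambda^I,E^I=O(N^{-\infty})$. Put $\zeta=-i\,\xi\cdot u$. If $I$ is a singleton, $h^I$ has type $(m_I,1)$ and its profile comes from the advection of the wave by $u$. Lemma~\ref{l:response} gives the claim, with
\[
\beta^{\{0\}}=-q^{-1}e^{ij\cdot x}\zeta,\qquad\beta^{\{1\}}=\dots=\beta^{\{q\}}=\zeta .
\]
Let $|I|\ge2$ and assume the claim for smaller sets. Then $\mathfrak r^I=O(N^{-\infty})$, since the other factors grow at most polynomially by Lemma~\ref{l:uniform}. By Lemma~\ref{l:product}, the first sum in \eqref{eq:recursion} has type $(m_I,3-2|I|)$ and the second has type $(m_I,2-2|I|)$. Only the first contributes to the profile of $h^I$, and Lemma~\ref{l:response} proves the claim. For the whole set, the same count shows that $h^{\{0,\dots,q\}}$ has type $(0,1-2q)$.

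It remains to find the profiles. Expression \eqref{eq:product} vanishes for $m=m'$. Hence $\beta^I=0$ whenever $0\notin I$ and $|I|\ge2$. By symmetry, $\beta^{\{0\}\cup J}=:\beta_r$ depends only on the size $r$ of $J\subset\{1,\dots,q\}$. For $r=1$, the first sum in \eqref{eq:recursion} has profile $\theta$ times
\begin{align*}
&(1+q)e^{ij\cdot x}\partial\zeta+\Bigl(1+\frac1q\Bigr)\zeta\,\partial e^{ij\cdot x}-\frac1q\Bigl(1+\frac1q\Bigr)\partial(e^{ij\cdot x}\zeta)\\
&\qquad=\frac{q^2-1}{q^2}\bigl[q\,e^{ij\cdot x}\partial\zeta+\partial(e^{ij\cdot x}\zeta)\bigr],
\end{align*}
and $\beta_1$ is $-(q-1)^{-2}$ times this function. For $2\le r\le q-1$, the term containing $v_0$ has profile zero, and
\[
\beta_r=-\frac r{(q-r)^2}\Bigl(1+\frac1{q+1-r}\Bigr)\partial\beta_{r-1}.
\]
In the same way, $h^{\{0,\dots,q\}}$ has profile $-2q\,\PP(\theta\,\partial\beta_{q-1})$. This is a nonzero multiple of $G_qu$, and $E^{\{0,\dots,q\}}=\Lambda h^{\{0,\dots,q\}}$.
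\end{proof}

\subsection{Products}

Let $P,Q$ be complex polynomials in finitely many Fourier coefficients of $u$. We enlarge $K$ so that they depend only on $\Pi_Ku$. For $l\in\Z^d$, define the Galerkin fields
\[
G^N_1(u)=P(u)\,\PP(\theta e^{ik_N\cdot x}),\qquad G^N_2(u)=Q(u)\,\PP(\theta e^{i(l-k_N)\cdot x}).
\]

\begin{proposition}\label{p:product}
The derivatives of $E(z,f,G+s_1G_1^N+s_2G_2^N)$ satisfy $E^{\{1\}},E^{\{2\}}=O(N^{-\infty})$, and
\[
N^4E^{\{1,2\}}\to-2i\,(\theta\cdot l)\,\Lambda\bigl(P(u)Q(u)\,\PP(\theta e^{il\cdot x})\bigr)
\]
boundedly and pointwise in the parameters.
\end{proposition}
\begin{proof}
By Lemma~\ref{l:response}, $u^{\{1\}}$ and $u^{\{2\}}$ are packets of types $(1,-2)$ and $(-1,-2)$, with profiles $P(u)\theta$ and $Q(u)e^{il\cdot x}\theta$. The first derivatives of $\lambda$, $E$ and $\Pi_Ku$ are $O(N^{-\infty})$. The source for the mixed derivative is thus $-B_s(u^{\{1\}},u^{\{2\}})+O(N^{-\infty})$. Now apply Lemma~\ref{l:product}, noting that $P(u)$ and $Q(u)$ do not depend on $x$.
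\end{proof}

\begin{remark}\label{r:vitali}
The functions in both propositions are holomorphic in finitely many parameters. By Vitali's theorem they converge locally uniformly, together with all their derivatives.
\end{remark}

\section{From steady forces to Galerkin fields}\label{s:identities}

In Section~\ref{s:persist} we combine the two limits to show that identities valid for steady forces extend to Galerkin fields. Theorem~\ref{th:trans} follows in Section~\ref{s:prooftrans}.

\subsection{Persistence of analytic identities}\label{s:persist}

Fix a chart and a real trigonometric polynomial force $f_1$, possibly zero. Take a ball $U\subset\FF$ and a polydisc $\mathcal Z\subset\C^{n+1}$ with real center, such that $(z,f+\tau f_1)\in\UU$ for $(z,\tau)$ near $\overline{\mathcal Z}$ and $f$ in a complex neighborhood of $U$. Let $\OO$ be the Banach space of bounded holomorphic maps $\mathcal Z\to\C^{n'}$ which are real at real points. We regard the reduced equation as a single element
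\[
\E(f,G):(z,\tau)\mapsto E(z,f+\tau f_1,G)
\]
of $\OO$, or of its complexification. It depends analytically on $(f,G)$.

\begin{proposition}\label{p:identity}
Let $f_*\in U$ be a trigonometric polynomial, and let $\varphi$ be an analytic function near $\E(f_*,0)$ in $\OO$. Suppose that $\varphi(\E(f,0))=0$ for all $f\in\FF$ near $f_*$. Then $\Phi(G)=\varphi(\E(f_*,G))$ satisfies
\begin{equation}\label{eq:allderivatives}
\partial_{H_1}\cdots\partial_{H_r}\Phi(0)=0\qquad\text{for all }r\ge0\text{ and }H_1,\dots,H_r\in\Gal_\C .
\end{equation}
\end{proposition}
\begin{proof}
We extend $\varphi$ holomorphically. By linearity we may assume that each $H_i$ is a monomial in the Fourier coefficients times a single Fourier mode. Give such a field the weight $0$ if it is constant, and $2\delta-1$ if it has degree $\delta\ge1$. We use induction on the total weight of $H_1,\dots,H_r$, for all $r$ at once. Total weight zero is the hypothesis, because $\E(f_*,g)=\E(f_*+g,0)$ for constant $g$.

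Suppose that $H_r$ has degree $\delta\ge1$. If $H$ is a Galerkin field or one of the operators \eqref{eq:Gq}, define
\[
T(H)=\partial_{H_1}\cdots\partial_{H_{r-1}}\Big|_{G=0}D\varphi(\E(f_*,G))\bigl[\Lambda H(u)\bigr],
\]
where $\Lambda H(u)$ is regarded as a function of $(z,\tau)$ depending on $G$. By \eqref{eq:dE}, we must show that $T(H_r)=0$.

Consider either of the two families of perturbations from Section~\ref{s:estimates}, and differentiate $\Phi$ once in each $s_i$. By the chain rule, the result is $D\varphi$ applied to the full mixed derivative of $\E$, plus terms involving only derivatives over proper subsets. The latter are $O(N^{-\infty})$. By Remark~\ref{r:vitali}, the rescaled limit $N\to\infty$ commutes with $\partial_{H_1}\cdots\partial_{H_{r-1}}$.

\emph{The case $\delta\ge2$.} Write the monomial in $H_r$ as $PQ$, with degrees $\delta-1$ and $1$, and let $l$ be the wave vector of $H_r$. The fields $G^N_1,G^N_2$ have total weight $2\delta-2$. By induction,
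$\partial_{H_1}\cdots\partial_{H_{r-1}}\partial_{G_1^N}\partial_{G_2^N}\Phi(0)=0$.
Proposition~\ref{p:product} gives
\[
(\theta\cdot l)\,T\bigl(PQ\,\PP(\theta e^{il\cdot x})\bigr)=0 .
\]
The unit vectors $\theta$ with $\theta\cdot l\ne0$ span $\R^d$, so $T(H_r)=0$.

\emph{The case $\delta=1$.} Let $H_r$ map the mode $l_0\ne0$ to the mode $l_0+j\ne0$. The mixed $s$-derivative of $\Phi(G+g_N(s))$ is a linear combination of derivatives of $\Phi$ along constant fields. The induction hypothesis and Proposition~\ref{p:linear} therefore give $T(G_q)=0$ for every $q\ge2$.

Take $\theta$ with rationally independent coordinates, so that the numbers $\alpha_l=\theta\cdot l$ are distinct. Set
\[
L_lu=(\xi\cdot u_l)\,\PP(\theta e^{i(l+j)\cdot x}),\qquad t_l=T(L_l).
\]
By Lemma~\ref{l:uniform} and Cauchy's estimates, $|t_l|\le Ce^{-\rho|l|}$. In Fourier space, \eqref{eq:Gq} reads
\[
G_q=i^q\sum_l\frac{d}{d\alpha}\bigl[\alpha(\alpha+\alpha_j)^q\bigr]_{\alpha=\alpha_l}L_l ,
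\]
and $T$ may be applied term by term. Consequently
\begin{equation}\label{eq:moments}
\sum_lt_l\,\frac{d}{d\alpha}\bigl[\alpha(\alpha+\alpha_j)^2\phi(\alpha)\bigr]_{\alpha=\alpha_l}=0
\end{equation}
for every polynomial $\phi$.

For $\phi(\alpha)=e^{ib\alpha}$, the left-hand side of \eqref{eq:moments} is holomorphic in the strip $|\operatorname{Im}b|<\rho$, and its Taylor series at $b=0$ vanishes. So it vanishes for all real $b$. Integrating in $b$ extends \eqref{eq:moments} to all Schwartz functions. Now take
\[
\phi(\alpha)=(\alpha-\alpha_{l_0})\exp\bigl(-(\alpha-\alpha_{l_0})^2/\varepsilon^2\bigr).
\]
As $\varepsilon\to0$, $\phi$ tends to zero uniformly and $\phi'$ tends boundedly to the indicator function of $\{\alpha_{l_0}\}$. Dominated convergence gives $\alpha_{l_0}\alpha_{l_0+j}^2\,t_{l_0}=0$, that is, $t_{l_0}=0$.

We have shown that $T$ annihilates $u\mapsto\PP(Mu_{l_0}e^{i(l_0+j)\cdot x})$ for $M=\theta\xi^T$ and a dense set of orthonormal pairs $(\theta,\xi)$. These matrices span the traceless matrices. Since $l_0\cdot u_{l_0}=0$, adding a multiple of $l_0l_0^T$ to $M$ does not change the field. So $T$ annihilates this field for every $M$, and $T(H_r)=0$.
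\end{proof}

\subsection{Proof of Theorem~\ref{th:trans}}\label{s:prooftrans}

We first prove the following statement for each fixed trigonometric polynomial $f_1$. Part (a) is the case $f_1=0$.
\begin{itemize}
\item[$(*)$] For $f$ outside a negligible set, $\Ran D_W\F+\R f_1=\Y$ at every unfoldable zero of $\F(\cdot,f+\tau f_1)$, for every $\tau\in\R$.
\end{itemize}
By a countable covering, it suffices to work with one chart and one choice of $U$ and $\mathcal Z$. Failure of $(*)$ then means that, for $\E=\E(f,0)$, the system
\begin{equation}\label{eq:singular}
\E(z,\tau)=0,\qquad\eta\cdot D_{(z,\tau)}\E(z,\tau)=0,\qquad|\eta|^2=1
\end{equation}
has a real solution $(z,\tau,\eta)$. Suppose this happens for a non-negligible set of forces. Lemma~\ref{l:branch} yields a trigonometric polynomial $f_*$ and analytic maps $z(\E),\tau(\E),\eta(\E)$, defined near $\E(f_*,0)$ in $\OO$, which solve \eqref{eq:singular} whenever $\E=\E(f,0)$ with $f$ near $f_*$. Proposition~\ref{p:identity} applies to each component of
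\[
\varphi(\E)=\E\bigl(z(\E),\tau(\E)\bigr).
\]
For every $G\in\Gal$ it gives, at $f_*$,
\[
\partial_GE+D_{(z,\tau)}\E\;\partial_G(z,\tau)=0 .
\]
Pairing with $\eta$ shows that $\eta\cdot\partial_GE=0$ for all $G\in\Gal$. As also $\eta\cdot D_zE=0$, this contradicts \eqref{eq:unfold}.

Suppose now that (b) fails for a non-negligible set of forces. Then, in some chart, the system
\[
E(z,\mu f,0)=0,\qquad\eta\cdot D_zE=0,\qquad\eta\cdot\Lambda f=0,\qquad|\eta|^2=1
\]
is solvable, with $\mu>0$, for a non-negligible set of $f$. Lemma~\ref{l:branch} with $\OO=\FF$ gives an analytic solution $z(f),\mu(f),\eta(f)$ near some $f_*$. Differentiate the first equation along $g\in\FF$ and pair it with $\eta$. The other equations leave $\mu\,\eta\cdot\Lambda g=0$. So all along this solution, $\eta$ annihilates $\Ran D_zE$ and $\Lambda\FF$.

The derivative of $f\mapsto\mu(f)f$ at $f_*$ is $g\mapsto\mu g+(\partial_g\mu)f_*$. Hence $(f,\tau)\mapsto\mu(f)f-\tau f_*$ is a submersion at $(f_*,0)$, and its image contains an open set. Every force in this open set violates $(*)$ with $f_1=f_*$. This is impossible by Lemma~\ref{l:negligible}.\qed

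\section{Application to equilibria, periodic orbits and connections}\label{s:application}

It remains to choose suitable models. Section~\ref{s:jets} treats jets along equilibria and periodic orbits, and Section~\ref{s:connections} treats connecting orbits. The main results are assembled in Section~\ref{s:main}. We use freely the smoothing, time analyticity and backward uniqueness of strong solutions \cite{Temam}, and the local invariant manifold theory of parabolic equations \cite{Henry}.

\subsection{Jets along equilibria and periodic orbits}\label{s:jets}

Let $y\in\R^c$, let $S$ be a diagonal matrix with entries $\pm1$, and let $r\ge0$. Let $\A$ be the algebra of polynomials $a(t,y)$ in $y$, modulo terms of degree larger than $r$, whose coefficients are continuous in $t$ and which satisfy
\[
a(t+2\pi,y)=a(t,Sy).
\]
Let $\A^1$ consist of those with $C^1$ coefficients. A \emph{jet field} is a derivation
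\[
Z=g(y)\partial_t+Y(y)\cdot\partial_y ,
\]
where $g,Y$ are polynomials modulo degree larger than $r$, with $Y(0)=0$, $g(Sy)=g(y)$ and $Y(Sy)=SY(y)$.

Any linear space $\dd$ of jet fields defines a model, whose parameter is a field $D\in\dd$ with $g(0)>0$. Indeed, \eqref{eq:resolvent} holds for $g(0)\partial_t$. It holds for $g(y)\partial_t$ by a finite Neumann series, as $g-g(0)$ is nilpotent and commutes with $\partial_t$. The operator $Y\cdot\partial_y$ is a bounded perturbation. For equilibria we suppress the variable $t$, here and below.

A solution of $Du=\Delta u-B(u,u)+f$ is \emph{embedded} if its coefficients are smooth in $t$ with values in $H^3$, the orbit $u(\cdot,0)$ has minimal period $2\pi$, and $\partial_tu,\partial_{y_1}u,\dots,\partial_{y_c}u$ are linearly independent at each point of $\{y=0\}$. For $r=0$ we take $c=0$. By Lemma~\ref{l:appendix}, an embedded solution lies in $\X$.

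\begin{lemma}\label{l:count}
An embedded solution $(D,u)$ is an unfoldable zero. If $\zz\supset\dd$ is a space of jet fields with $[\zz,\dd]\subset\dd$, then $\Ran D_W\F$ has codimension at least $\dim\zz-\dim\dd$.
\end{lemma}
\begin{proof}
For large $R$, the operator $D-\Delta+R:\X\to\Y$ is invertible. It differs from $D_u\F$ by a compact operator, by \eqref{eq:B} and the compactness of $\A^1\subset\A$. So $D_W\F$ is Fredholm of index $\dim\dd$.

For large $K$, the map $\Pi_Ku$ embeds a neighborhood of the circle $\{y=0\}$ in a Euclidean space. Every smooth element of $\A$ is therefore the jet of a smooth function of $\Pi_Ku$. Approximating that function by polynomials in $C^r$, we see that $\{G(u):G\in\Gal\}$ is dense in $\Y$. As the range is closed of finite codimension, the zero is unfoldable.

Applying $Z\in\zz$ to the equation shows that $([Z,D],Zu)$ lies in the kernel of $D_W\F$; here $Zu\in\X$ by Lemma~\ref{l:appendix}. The map $Z\mapsto Zu$ is injective because $u$ is embedded. So the kernel has dimension at least $\dim\zz$.
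\end{proof}

We next construct the jets associated with critical spectrum. Let $\gamma$ be a periodic orbit of minimal period $T$. Let $M$ be the restriction of its monodromy operator to the generalized eigenspace of the multipliers of modulus one, which has dimension $1+c$ and contains $\dot\gamma(0)$. Write $M=\tilde Se^{T\tilde A}$, where $\tilde S$ is $-1$ on the generalized eigenspace of $-1$ and is $1$ on the others, and where $\tilde A$ is real, commutes with $\tilde S$, and annihilates $\dot\gamma(0)$. Choose a basis starting with $\dot\gamma(0)$ in which $\tilde S$ is diagonal and $\tilde A$ is block upper triangular. Its diagonal blocks are $0$ or multiples of the $2\times2$ rotation generator $J$. Let $b$ be the number of diagonal blocks after the first. Then $\gamma$ is hyperbolic exactly when $b=0$.

Compose the linearized flow along $\gamma$ with $e^{-t\tilde A}$ and apply it to this basis. We obtain functions $\dot\gamma,\phi_1,\dots,\phi_c$, each periodic or antiperiodic. After rescaling time, $u=\gamma+\sum_iy_i\phi_i$ is an embedded solution with $r=1$, for a field
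\[
D=(\omega+\kappa\cdot y)\partial_t+Ay\cdot\partial_y ,
\]
where $A$ is the part of $\tilde A$ acting on the last $c$ coordinates. For an equilibrium, we use instead the generalized eigenspace of the imaginary eigenvalues, and $b$ is the total number of blocks.

Let $\zz$ consist of all jet fields of the last form in which $A$ has the given block triangular shape, with arbitrary real numbers in the $1\times1$ diagonal blocks and arbitrary combinations of $I$ and $J$ in the $2\times2$ ones. Let $\dd\subset\zz$ be the subspace in which all diagonal blocks are traceless. The diagonal blocks of a bracket vanish, so
\begin{equation}\label{eq:linearcount}
D\in\dd,\qquad[\zz,\dd]\subset\dd,\qquad\dim\zz-\dim\dd=b .
\end{equation}

\subsection{Connecting orbits}\label{s:connections}

Let $\gamma^-$ and $\gamma^+$ be hyperbolic equilibria or periodic orbits, possibly equal. Let $u$ be an entire solution, distinct from them, which tends to $\gamma^\pm$ as $t\to\pm\infty$. The convergence is exponential, with asymptotic phase. Transversality along $u$ means that
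\begin{equation}\label{eq:transverse}
T_{u(t)}W^u(\gamma^-)+T_{u(t)}W^s_{\rm loc}(\gamma^+)=H^1\qquad\text{for large }t.
\end{equation}

Fix a smooth function $\chi^+:\R\to[0,1]$, equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$, and put $\chi^-=1-\chi^+$. Let $\A^\pm$ be $C(\R/2\pi\Z)$ or $\R$, according as $\gamma^\pm$ is periodic or stationary. For $\varepsilon\in\{1,\frac12,\frac13,\dots\}$, let $\A^0$ be the space of functions $a$ with $\cosh(\varepsilon t)a\in C_0(\R)$, and set
\[
\A=\chi^-\A^-\oplus\chi^+\A^+\oplus\A^0,\qquad D_\omega=(\omega^-\chi^-+\omega^+\chi^+)\partial_t,\quad\omega^\pm>0 .
\]
The operator $D_\omega$, with domain $\A^1=\{a\in\A:a'\in\A\}$, generates a strongly continuous group on $\A$. So this is a model. Let $\omega^\pm$ be the frequency of $\gamma^\pm$, or $1$ for an equilibrium, and let $\varepsilon$ be small. After the corresponding change of time, $u$ is a zero of $\F$, and it lies in $\X$ by Lemma~\ref{l:appendix}.

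\begin{lemma}\label{l:connection}
For small $\varepsilon$ this zero is unfoldable. If $\Ran D_W\F=\Y$, then \eqref{eq:transverse} holds.
\end{lemma}
\begin{proof}
Let $\X^0,\Y^0$ be the subspaces with coefficients in $\A^0$. Then $D_u\F$ maps $\X^0$ to $\Y^0$. On the quotients it induces the linearizations about $\gamma^\pm$, which are Fredholm. By hyperbolicity these become onto when the variations of $\omega^\pm$ are included. Hence $\Ran D_W\F+\Y^0=\Y$.

For small $\varepsilon$, the linearized equation conjugated by the weight has exponential dichotomies on both half-lines, with finite dimensional unstable spaces \cite[Chapter 7]{Henry}. For such an equation the Fredholm alternative holds \cite{Palmer,Blazquez}: the solutions in $C_0(\R,H^1)$ form a finite dimensional space, and the sources in $C_0(\R,H^0)$ which admit a solution in $C_0(\R,H^1)$ form a closed subspace of finite codimension. When the source corresponds to an element of $\Y^0$, the solution corresponds to an element of $\X^0$ by Lemma~\ref{l:appendix}. So $D_u\F:\X^0\to\Y^0$ is Fredholm, and therefore so is $D_W\F$.

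To prove unfoldability, it now suffices to approximate each $a\in C_c(\R)$, in $\A$, by polynomials in the Fourier coefficients of $u$. By backward uniqueness, $u$ is injective and avoids $\gamma^\pm$. So $a$ defines a continuous function on the compact closure of the orbit, vanishing on $\gamma^\pm$. For large $K$ there is a smooth function $\chi$ of $\Pi_Ku$ which equals $1$ on $u(\operatorname{supp}a)$ and vanishes near $\gamma^\pm$. By the Stone-Weierstrass theorem, polynomials $P(u(t))$ approximate $a$ uniformly. The functions $(\chi P)(u(t))$ are supported in a fixed interval, so they approximate $a$ in $\A$. Finally, approximate each $\chi P$ by polynomials in $C^1$. Since $\Pi_K(u-\gamma^\pm)$ decays faster than the weight grows, this approximation converges in $\A$ along the orbit.

Suppose that \eqref{eq:transverse} fails, and take a nonzero functional annihilating both tangent spaces. It extends to a solution $\psi$ of the adjoint equation on $\R$. By the dichotomies, $\psi$ decays exponentially at both ends, and $\langle\psi,\partial_tu\rangle=0$. In the original time variable, $h\mapsto\int\langle\psi,h\rangle\,dt$ is a nonzero functional on $\Y$. It annihilates $\Ran D_u\F$ by integration by parts. It also annihilates the variations of $\omega^\pm$, which are scalar multiples of $\partial_tu$ at each time. So $\Ran D_W\F\ne\Y$.
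\end{proof}

\subsection{Proofs of the main results}\label{s:main}

Only countably many models occur above and in the proofs below. We discard the union of their negligible sets from Theorem~\ref{th:trans}.

\begin{proof}[Proof of Theorem~\ref{th:KS}]
By Theorem~\ref{th:trans}(a), Lemma~\ref{l:count} and \eqref{eq:linearcount}, every equilibrium and every periodic orbit has $b=0$, and so is hyperbolic. Transversality then follows from Theorem~\ref{th:trans}(a) and Lemma~\ref{l:connection}. The scaling $f\mapsto\nu^{-2}f$ preserves negligible sets.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:finite}]
In two dimensions all periodic orbits lie in the compact global attractor. Infinitely many of them with period at most $T$ would have a subsequence converging, in the Hausdorff distance, to an equilibrium or a periodic orbit. The limit is hyperbolic, and hence an isolated invariant set. This is a contradiction.
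\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bif}]
Cover the exceptional set of Theorem~\ref{th:KS} for $\nu=1$ by zero sets $\{\Phi_i=0\}$ in balls $U_i$. Discard also the negligible set of $f$ for which $\mu f$ lies in one of these zero sets for some rational $\mu>0$. For any other $f$, the function $\mu\mapsto\Phi_i(\mu f)$ is analytic on an interval and nonzero at its rational points. It has only countably many zeros, which proves the first assertion.

Now fix any $\mu>0$. By Theorem~\ref{th:trans}(b) and Lemma~\ref{l:count}, no embedded solution can have $\dim\zz-\dim\dd\ge2$. We show that each degeneracy excluded by the theorem produces one.

\emph{Multiple critical spectrum.} By \eqref{eq:linearcount}, each orbit has $b\le1$. If two distinct orbits had $b=1$, we would use the products of their algebras and of their spaces $\dd$ and $\zz$. The proof of Lemma~\ref{l:count} applies unchanged because the orbits are disjoint, and the codimensions add up to $2$.

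\emph{Resonance.} Suppose that a periodic orbit has $A=\vartheta J$ with $\vartheta/\omega$ rational. Imposing this rational ratio on the elements of $\dd$ lowers $\dim\dd$ by one and preserves $[\zz,\dd]\subset\dd$. The codimension becomes $2$.

\emph{Nonlinear terms.} By normal form theory \cite{Iooss88,Kuznetsov}, the center manifold has coordinates $(t,y)$ in which the vector field is, up to terms of degree larger than $r$,
\begin{equation}\label{eq:normalforms}
\begin{array}{ll}
(\omega+c_1y+c_2y^2)\partial_t+ay^2\partial_y, & r=2,\ S=1,\\[2pt]
(\omega+c_1y^2)\partial_t+ay^3\partial_y, & r=3,\ S=-1,\\[2pt]
(\omega+c_1|y|^2)\partial_t+(\vartheta+c_2|y|^2)Jy\cdot\partial_y+a|y|^2y\cdot\partial_y,\quad & r=3,\ S=I .
\end{array}
\end{equation}
These are the saddle-node, period-doubling and Neimark-Sacker cases. Without the $\partial_t$ terms, the first and third lines are the saddle-node and Hopf cases for equilibria. The Taylor polynomial of the parameterization is an embedded solution. Suppose that $a=0$. Let $\dd$ be the space of all fields in the relevant line with $a=0$. Let $\zz$ be obtained from it by adjoining $y\cdot\partial_y$ and the field multiplying $a$. Modulo degree larger than $r$ we have $[\zz,\dd]\subset\dd$, and the codimension is $2$. Hence $a\ne0$.

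\emph{Transversal unfolding.} At a saddle-node, use the model with $r=0$. Its cokernel is one dimensional, so Theorem~\ref{th:trans}(b) gives $f\notin\Ran D_W\F$. This says that the $\mu$-derivative of the scalar bifurcation equation is nonzero.

In the other cases the orbit and its simple critical exponent continue smoothly in $\mu$. Let $\varsigma(\mu)$ be the real part of the exponent. We obtain a smooth family of solutions with $r=1$, for fields in $\dd+\varsigma(\mu)\,y\cdot\partial_y$, where $\dd$ is the space in \eqref{eq:linearcount}. If $\varsigma'$ vanished at the bifurcation, differentiating this family would give $f\in\Ran D_W\F$. Theorem~\ref{th:trans}(b) would then give $\Ran D_W\F=\Y$. This contradicts Lemma~\ref{l:count} with $b=1$, so $\varsigma'\ne0$.
\end{proof}

\section{Appendix}\label{s:appendix}

We check here that the solutions used in Section~\ref{s:application} belong to $\X$.

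\begin{lemma}\label{l:appendix}
Consider any model, and let the divergence free fields $u$ and $w$ have zero average and coefficients in $\A^1$.
\begin{itemize}
\item[\textup{(a)}] If $u$ solves $D_\lambda u-\Delta u+B(u,u)=f\in\FF$ mode by mode, and $\|(u\otimes u)_k\|_\A\le C|k|^{-3}$, then $u\in\X$.
\item[\textup{(b)}] If $u\in\X$, and $w$ solves $D_\lambda w-\Delta w+B_s(u,w)=h\in\Y$ mode by mode with $\sup_k\|w_k\|_\A<\infty$, then $w\in\X$.
\end{itemize}
\end{lemma}
\begin{proof}
In (a), \eqref{eq:resolvent} gives $\|u_k\|_\A\le C(|k|^{-2}|f_k|+|k|^{-4})$ for large $k$. This is summable because $d\le3$. Two applications of \eqref{eq:resolvent} and \eqref{eq:B} give $u\in\ell^1_1$ and then $u\in\X$.

In (b), the numbers $x_k=\|w_k\|_\A$ satisfy, for large $k$,
\[
x_k\le C|k|^{-2}\|h_k\|_\A+C|k|^{-1}\sum_l\|u_l\|_\A\,x_{k-l}.
\]
The sequence $|k|^{-1}$ belongs to $\ell^4$. By the inequalities of Young and H\"older, $x$ passes successively from $\ell^\infty$ to $\ell^4$, $\ell^2$, $\ell^{4/3}$ and $\ell^1$. We conclude as in (a).
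\end{proof}

The hypothesis of (a) holds for the orbits and jets of Section~\ref{s:application}. Indeed, since $f\in H^2$, parabolic smoothing shows that they are bounded in $H^3$. For a connecting orbit, $u-\gamma^\pm$ also decays exponentially in $H^3$. The bound follows because functions of Sobolev order $3$ form an algebra.

\end{document}
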